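\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\p}{\mathfrak p}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title[Frobenius classes in every short interval]
{Character values and Frobenius classes in every short interval}
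\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L/\Q(t)$ be a finite Galois extension whose geometric Galois group,
abelian or not, has prime power order. We prove unconditionally that for
almost all primes $p$, each Frobenius class allowed by the constant field
is attained in \emph{every} interval of
\[\exp\big(C\sqrt{\log p\,\log\log p}\big)\]
consecutive values of $t$. The Weil bound requires intervals longer than
$p^{1/2}$, and Burgess's bound, in the case of one character with a linear
argument, requires $p^{1/4}$. In particular, for almost all
$p\equiv1\pmod 3$, a cubic character takes every possible system of values
at given independent polynomials in each such interval. As a non-abelian
example, for almost all $p$ each such interval contains an $n$ for which a
given iterate of $X^2+n$ is irreducible modulo $p$.
\end{abstract}

\maketitle

\section{Introduction}

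\subsection{Characters in long and short intervals}
Let $\chi$ be a non-principal character modulo a prime $p$. Through
P\'olya's Fourier expansion, sums of $\chi$ over long intervals are governed
by its values at small primes. This has led to a precise understanding of
their maximum in families. Lamzouri and Nath \cite{LN} estimated the tail
of its distribution for cubic characters, and Dong and Wang \cite{DW}
treated every fixed odd order.

Much less is known about a short interval $(M,M+H]$ in an arbitrary
position. It is expected that $\chi$, if its order is fixed, takes all its
values there once $H\ge p^\ep$. For the Legendre symbol this is Vinogradov's
conjecture on gaps between non-residues. Burgess \cite{Bu62} proved it for
$H\ge p^{1/4+\ep}$, and showed in \cite{Bu63} that $\chi$ is constant on at
most $O(p^{1/4}\log p)$ consecutive integers. Even the Generalized Riemann
Hypothesis is not known to lower the exponent; see \cite{MSSX}. Cochrane
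\cite{Co} recently showed that $\chi$ is non-constant on sums of two
arbitrary sets of size $Cp^{2/5}$, which for intervals is weaker than
Burgess's result.

If one allows exceptional primes, Linnik \cite{Li} treated the intervals
$[1,p^\ep]$. For the Legendre symbol, Konyagin and Shparlinski \cite{KS} and
Munsch, Shparlinski, Sun and Xiao \cite{MSSX} treated very short intervals
away from the origin. In these results the interval is fixed first, and the
exceptional primes depend on it.

The value $\chi(n)$ is the Frobenius element at $t=n$ in a cyclic cover of
the line, and the same question arises for any cover. It includes the
problems of prescribing $\chi(f_1(n)),\dots,\chi(f_r(n))$, and of
prescribing the factorization of a polynomial $P(n,X)$ modulo $p$. Here the
general method is completion together with the Weil bound. It gives
equidistribution in intervals slightly longer than $p^{1/2}$; see Kurlberg
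and Rosenzweig \cite{KR} and Entin \cite{En}.

\subsection{The distribution of the largest gap over the primes}
Let $L/\Q(t)$ be a finite Galois extension with group $G$. Let $k$ be the
algebraic closure of $\Q$ in $L$, and let $G_0=\Gal(L/k(t))$ be the geometric
Galois group. By a \emph{class} we mean an orbit of $G_0$ acting on $G$ by
conjugation. Let $R$ be the integral closure of $\Z[t]$ in $L$. We fix
$\xi\in R$ with $L=\Q(t,\xi)$, and a non-zero multiple $\Delta\in\Z[t]$ of
$\prod_{\sigma\ne\sigma'}(\sigma\xi-\sigma'\xi)$.

Let $\p$ be a prime of $k$ above $p$, and let $n\in\Z$ with $p\nmid\Delta(n)$.
For each maximal ideal $\mathfrak M$ of $R$ containing $\p$ and $t-n$, there
is a unique $\sigma\in G$ such that $\sigma z\equiv z^p\pmod{\mathfrak M}$ for
all $z\in R$. These elements form one class, denoted $\Fr_\p(n)$ (see
Lemma~\ref{Lem:Hom}). We call a class \emph{admissible} at $\p$ if its
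elements satisfy $\sigma z\equiv z^p\pmod\p$ for all $z\in\cO_k$. Only such
classes can occur. Conversely, for large $p$ and admissible $\cC$, the
Bertini--Noether theorem and the Chebotarev theorem for function fields
\cite[Propositions 9.4.3 and 6.4.8]{FJ} give
\begin{equation}\label{Eq:Cheb}
\#\{n\bmod p\colon \Fr_\p(n)=\cC\}=\frac{|\cC|}{|G_0|}\,p+O(\sqrt p).
\end{equation}

Let $\gap_L(p)$ be the least $H$ with the following property: for every
$\p\mid p$ and every class $\cC$ admissible at $\p$, any $H$ consecutive
integers include an $n$ with $\Fr_\p(n)=\cC$. Our main result shows that when
$G_0$ has prime power order, the exponents $1/2$ and $1/4$ above can be
replaced by $o(1)$ for almost all $p$.

\begin{thm}\label{Thm:Main}
Suppose that $|G_0|$ is a power of a prime $\ell$, and let $0<\ep<1$. There is
a constant $C=C(L,\Delta,\ep)$ such that for large $Q$, uniformly in the range
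\begin{equation}\label{Eq:Range}
\exp\big(C\sqrt{\log Q\,\log\log Q}\big)\le H\le Q,
\end{equation}
we have
\[\#\{p\le Q\colon \gap_L(p)>H\}\ll \frac{Q}{H^{1-\ep}}.\]
In particular, $\gap_L(p)\le\exp\big(O(\sqrt{\log p\,\log\log p})\big)$ for a
set of primes of density one.
\end{thm}

\begin{rem}
One exceptional set of primes serves for all intervals, so the interval may
depend on $p$. By subdividing, we see that for almost all $p$ every interval
of length $p^\ep$ contains each admissible class $p^{\ep-o(1)}$ times.
\end{rem}

\begin{rem}
The theorem falls short of the full conjectures in three ways. It says
nothing about an individual prime. It does not give equidistribution, and
hence does not give the bound $o(H)$ for character sums. Finally, it excludes
groups whose order has two prime factors, and so does not reach primitive
roots. Our linear algebra takes place over $\F_\ell$, and bounds of this kind
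are known to fail modulo $6$; see Grolmusz \cite{Gr}.
\end{rem}

\subsection{Key ideas in the proof of Theorem \ref{Thm:Main}}
Suppose that for many primes $p$ a class $\cC$ is missing from a long
interval. We consider its first occurrences after that interval. The large
sieve shows that almost every algebraic number in a suitable family reduces
to one of these occurrences modulo one of these primes.

We then fix an algebraic number $\alpha$ and keep only the translates
$\alpha+m$ at which $\Delta$ has no large prime factor. The fibres of the cover
above them generate an $\ell$-extension of $k(\alpha)$ with little ramification.
Its Galois group may be enormous, but it has few generators. This forces the
matrix that records the occurrences of $\cC$, with rows indexed by primes and
columns by $m$, to have small rank over $\F_\ell$. The long gaps, however,
produce a large triangular submatrix.

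Since $\Delta$ has arbitrary degree, we cannot find enough smooth values at
rational points. We therefore let the minimal polynomial of $\alpha$ vary. This
leads us to count smooth algebraic integers in very narrow regions, which we
do by van der Corput's method.

Several ingredients are borrowed. Combining smooth numbers with the large
sieve is Linnik's idea \cite{Li}. Linear algebra on smooth numbers comes from
factoring algorithms, and auxiliary polynomials with a prescribed root modulo
$p$ from the number field sieve \cite{BLP}. Multiplicative dependences among
smooth integers in a short interval were exploited by Bui, Pratt and Zaharescu
\cite{BPZ}. Counting modulo powers of an augmentation ideal goes back to the
work of Golod and Shafarevich \cite{GS}.

\subsection{Applications to characters and to polynomials}
In the next two statements $\ep$ is fixed, $Q$ is large, and $H$ satisfies
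\eqref{Eq:Range} with a constant $C$ depending on the fixed data. The first is
the Kummer case, and $q=3$ corresponds to cubic characters.

\begin{cor}\label{Cor:Char}
Let $q>1$ be a power of a prime $\ell$. Let $f_1,\dots,f_r\in\Z[t]$ be non-zero
and multiplicatively independent modulo $\ell$-th powers in $\Qb(t)$. Then the
following holds for all but $O(Q/H^{1-\ep})$ primes $p\le Q$. For every
character $\chi\pmod p$ of order $q$ and all $q$-th roots of unity
$\omega_1,\dots,\omega_r$, every interval of length $H$ contains an integer $n$
with
\[\chi(f_1(n))=\omega_1,\quad\dots,\quad\chi(f_r(n))=\omega_r.\]
\end{cor}

The second concerns conditions which in general cannot be expressed through
characters of polynomials in $n$.

\begin{cor}\label{Cor:Poly}
Let $P\in\Z[t][X]$ be monic and separable, with a Galois group over $\Qb(t)$ of
prime power order. For all but $O(Q/H^{1-\ep})$ primes $p\le Q$, each
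factorization type of a squarefree specialization $P(n,X)\bmod p$ occurs in
every interval of length $H$.

If $P$ is a fixed iterate of $X^2+t$, then for all but $O(Q/H^{1-\ep})$ primes
$p\le Q$, every interval of length $H$ contains an $n$ for which $P(n,X)$ is
irreducible modulo $p$.
\end{cor}

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$. The letter $p$ denotes a prime, and $\cO_K$ is the
ring of integers of a number field $K$. We regard $k$ as a subfield of $\Qb$.
Implied constants may depend on $L$, $\Delta$, the polynomial $F$ chosen below,
and the fixed parameters $\ep,\delta,\lambda$.

\section{Key components of the proof of Theorem \ref{Thm:Main}}

Fix a class $\cC$. Fix also $F\in\Z[t]$, of degree $d\ge1$ and leading
coefficient $a$, which has no repeated root and vanishes at every root of
$\Delta$. Given $H$ and $B\ge H^d$, we put
\[\cG(B)=\Big\{at^d+\sum_{0\le i<d}g_it^i\colon g_i\in\Z,\ |g_i|\le BH^{-i}\Big\},\]
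so that $|\cG(B)|\asymp B^dH^{-d(d-1)/2}$. The shape of this box is chosen to
be stable under translation. Indeed, by the binomial theorem,
\begin{equation}\label{Eq:Shift}
g\in\cG(B),\ |m|\le H\quad\Longrightarrow\quad g(t+m)\in\cG(c_1B),
\qquad c_1=2^{d+1}|a|.
\end{equation}
We say that $g$ is \emph{$y$-smooth} if the resultant $\Res(F,g)$ is non-zero
and has no prime factor above $y$. The first component provides many such
polynomials.

\begin{thm}\label{Thm:Smooth}
Let $0<\delta<1$. If $C$ and $Q$ are large enough and $H$ satisfies
\eqref{Eq:Range}, then there is $B$ with $Q^2H^d\le B\le Q^{O(1)}$ such that at
least $H^{-\delta}|\cG(B)|$ elements of $\cG(B)$ are $H^\delta$-smooth.
\end{thm}

Call an integer $n$ a \emph{hit} for $\p$ if $p\nmid\Delta(n)$ and
$\Fr_\p(n)=\cC$. Given a positive integer $J$, a hit $n$ is \emph{isolated} if
$[n-H,n)$ contains fewer than $J$ hits for $\p$. We say that $g$ is
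\emph{marked} if, for some $\p$ above a prime $p>y$, an isolated hit for $\p$
is a simple root of $g$ modulo $p$. The second component says that few
translates of a polynomial are both smooth and marked.

\begin{thm}\label{Thm:Rank}
Suppose that $|G_0|$ is a power of $\ell$. Let $y$ be large and let
$g\in\cG(B)$, where $B\le e^y$. The number of integers $1\le m\le H$ for which
$g(t-m)$ is $y$-smooth and marked is $\ll Jy^{|G_0|}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{Thm:Main} assuming Theorems
\ref{Thm:Smooth} and \ref{Thm:Rank}]
We may suppose that $H$ is an integer. By \eqref{Eq:Cheb}, we have
$\gap_L(p)\le p$ for large $p$, so only $O(1)$ primes $p\le H$ are counted. Let
$\cP$ be the set of primes $H<p\le Q$ such that, for some $\p\mid p$ at which
$\cC$ is admissible, there are $H$ consecutive integers containing no hit. As
there are at most $|G|$ classes, it suffices to prove
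$|\cP|\ll Q/H^{1-\ep}$. Assume that $\cP$ is non-empty, put
\[\delta=\frac{\ep}{4(|G_0|+1)},\qquad y=H^\delta,\qquad
J=\lfloor H^{1-\ep/2}\rfloor,\]
and take $B$ from Theorem \ref{Thm:Smooth}.

We first count the polynomials which are not marked. For $p\in\cP$, let
$n_1<\dots<n_J$ be the first $J$ hits following such a block of $H$ integers.
They are distinct modulo $p$, since by \eqref{Eq:Cheb} a period contains
$\gg p>H$ hits. They are isolated, since the only possible hits in
$[n_j-H,n_j)$ are $n_1,\dots,n_{j-1}$.

Write $g=g^*+g_0$ and fix $g^*=at^d+\dots+g_1t$. Since $p\nmid ad$, the
derivative of $g^*$ vanishes modulo $p$ at fewer than $d$ of the $n_j$, and $g^*$
takes each value modulo $p$ at most $d$ times. Hence there are at least
$(J-d)/d$ residue classes of $g_0$ modulo $p$ for which $g$ is marked. We apply
the large sieve (Lemma \ref{Lem:Sieve}) to $g_0$, recalling that $B\ge Q^2$, and
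sum over $g^*$. This gives
\begin{equation}\label{Eq:Unmarked}
\#\{g\in\cG(B)\text{ not marked}\}\ll\frac{Q}{J|\cP|}\,|\cG(B)|.
\end{equation}

Next, let $g\in\cG(B)$ be $y$-smooth and marked. For each $1\le m\le H$ we can
write $g(t)=h(t-m)$ with $h\in\cG(c_1B)$, by \eqref{Eq:Shift}. Moreover
$c_1B\le Q^{O(1)}\le e^y$. Counting the pairs $(h,m)$ with Theorem
\ref{Thm:Rank}, we obtain
\begin{equation}\label{Eq:Marked}
\#\{g\in\cG(B)\text{ $y$-smooth and marked}\}
\ll\frac{Jy^{|G_0|}}{H}|\cG(B)|\le H^{-\delta-\ep/4}|\cG(B)|.
\end{equation}
By Theorem \ref{Thm:Smooth} and \eqref{Eq:Marked}, at least
$\frac12H^{-\delta}|\cG(B)|$ polynomials are not marked. Therefore
\eqref{Eq:Unmarked} yields $|\cP|\ll QH^\delta/J\ll Q/H^{1-\ep}$.

For the last assertion, take $H$ at the lower end of \eqref{Eq:Range} and
discard the primes $p\le\sqrt Q$.
\end{proof}

\subsection{Organization of the paper}
Section \ref{Sec:Prelim} lists the classical results that we use. Theorems
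\ref{Thm:Smooth} and \ref{Thm:Rank} are proved in Sections \ref{Sec:Smooth} and
\ref{Sec:Rank}, which are independent of each other. The corollaries are
deduced in Section \ref{Sec:Cor}.

\section{Preliminary Results}\label{Sec:Prelim}

\subsection{Specializations}
The rings of invariants of $R$ are $R^G=\Z[t]$ and $R^{G_0}=\cO_k[t]$.

\begin{lem}\label{Lem:Hom}
Let $G'$ be a subgroup of $G$ and $\Omega$ an algebraically closed field. Every
ring homomorphism $R^{G'}\to\Omega$ extends to some $\psi\colon R\to\Omega$, and
its extensions are the maps $\psi\circ\sigma$ with $\sigma\in G'$. If
$\psi(\Delta)\ne0$, then the maps $\psi\circ\sigma$ with $\sigma\in G$ take
distinct values at $\xi$.
\end{lem}

\begin{proof}
The first statement holds for any finite group acting on a commutative ring
\cite[Chapter V, \S2]{Bo}. The second holds because $\sigma\xi-\sigma'\xi$
divides $\Delta$ in $R$ when $\sigma\neq\sigma'$.
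\end{proof}

If $\psi\colon R\to\overline{\F}_p$ sends $t$ to $n\in\F_p$, then $\psi$ and
$z\mapsto\psi(z)^p$ agree on $\Z[t]$. The lemma with $G'=G$ thus gives the
Frobenius element defined in the introduction. With $G'=G_0$, it shows that
the ideals $\mathfrak M$ containing $\p$ and $t-n$ are conjugate under $G_0$, so
that $\Fr_\p(n)$ is a class.

\subsection{The large sieve, exponential sums and prime elements}

\begin{lem}[The large sieve; see \cite{Mo}]\label{Lem:Sieve}
A subset of $N$ consecutive integers which omits $\omega(p)$ residue classes
modulo each prime $p\le Q$ has at most
$(N+Q^2)\big(\sum_{p\le Q}\omega(p)/p\big)^{-1}$ elements.
\end{lem}

\begin{lem}[van der Corput; see {\cite[Theorems 5.9, 5.11, 5.13]{Ti}}]
\label{Lem:vdC}
Let $j\ge2$ and $T=2^{j-1}$. Let $\phi$ be a real function of class $C^j$ on an
interval $I$ of length at most $Y$, and suppose that
$0<\Lambda\le|\phi^{(j)}|\le h\Lambda$ on $I$. Then
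\[\sum_{x\in I\cap\Z}e(\phi(x))\ll_j
h^{2/T}Y\Lambda^{1/(2T-2)}+Y^{1-2/T}\Lambda^{-1/(2T-2)}+1.\]
\end{lem}

\begin{lem}[Hecke \cite{He}; see also \cite{Mi}]\label{Lem:Hecke}
Let $K$ be a number field and $V$ a non-empty open subset of $K\otimes\R$. For
large $Y$, there are $\gg_{K,V}Y^{[K:\Q]}/\log Y$ elements of $\cO_K\cap YV$
which generate a prime ideal.
\end{lem}

\section{Polynomials with a smooth resultant: Proof of Theorem
\ref{Thm:Smooth}}\label{Sec:Smooth}

Let $\A=\R[t]/(F)$, which we identify with the real polynomials of degree less
than $d$. For $z\in\A$ we put
\[\|z\|=\max_{F(\theta)=0}|z(\theta)|,\qquad N(z)=\prod_{F(\theta)=0}z(\theta).\]
The algebra $\Q[t]/(F)$ is a product of at most $d$ number fields $K_i$, and
$\cO=\prod_i\cO_{K_i}$ is a lattice in $\A$. We define $\exp$ on $\A$, and $\log$
on $\|z-1\|<1$, by their power series. Let
\[U=\{z\in\A\colon\|z-1\|\le1/4\},\qquad \B=\cO\cap YU,\]
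where $Y$ is large. Then $|\B|\asymp Y^d$. Since $e^{1/5}<5/4$, the set $\log U$
contains the ball $\|z\|\le1/5$. For a real linear form $u$ on $\A$, with dual
norm $|u|$, we put
\[\mu(u)=\frac1{|\B|}\sum_{s\in\B}e\big(u(\log(s/Y))\big).\]

We shall need products of elements of $\B$ to be spread out at scales far below
$1/Y$. This will follow from the next estimate.

\begin{lem}\label{Lem:Exp}
For each $\lambda\ge1$ there is $\kappa>0$ such that $\mu(u)\ll|u|^{-\kappa}$ for
$1\le|u|\le Y^\lambda$.
\end{lem}

\begin{proof}
Let $j\ge2$ be the least integer with $|u|Y^{-j}\le Y^{-1/2}$. Then
$j\le\lambda+2$, and $|u|Y^{-j}>Y^{-3/2}$ if $j\ge3$. Put
\[T=2^{j-1},\qquad W=\min(|u|,Y),\qquad\eta=W^{-1/(8T)}.\]
Call $z\in U$ \emph{bad} if $|u(z^{-j})|<\eta|u|$. On $\|z-1\|\le1/2$, the map
$z\mapsto z^{-j}$ is Lipschitz, has Jacobian of size $\asymp1$, and has fibres of
size at most $j^d$. Hence the points within $O(1/Y)$ of a bad point form a set of
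volume $\ll\eta+1/Y\ll\eta$. It follows that $s/Y$ is bad for $\ll\eta Y^d$
elements $s\in\B$.

The set $\B$ is covered by $O(Y^{d-1})$ cosets $s+\Z$. On one of them, write
$z=(s+x)/Y$ and $\phi(x)=u(\log z)$, where $x$ ranges over the real interval on
which $z\in U$. Then
\[\phi^{(j)}(x)=(-1)^{j-1}(j-1)!\,Y^{-j}u(z^{-j}),\]
and this is a rational function of $x$ of degree at most $jd$. Thus the $x$ for
which $z$ is not bad form $O(1)$ intervals of length at most $Y$. On each of
them Lemma \ref{Lem:vdC} applies with $\Lambda=\eta|u|Y^{-j}$ and $h\ll1/\eta$.

The first term in that lemma is $\ll\eta^{-1}Y^{1-1/(4T)}$. If $j=2$, the second
equals $Y(\eta|u|)^{-1/2}$. If $j\ge3$, then $T\ge4$ and the second is at most
\[\eta^{-1}Y^{1-2/T+3/(4T-4)}\le\eta^{-1}Y^{1-1/T}.\]
Each interval therefore contributes $\ll\eta^{-1}YW^{-1/(4T)}=\eta Y$. We
conclude that $\mu(u)\ll\eta$, which suffices since $W\ge|u|^{1/\lambda}$.
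\end{proof}

\begin{lem}\label{Lem:Local}
For each $\lambda\ge1$ there is an integer $r$ with the following property. If $Y$
is large, $Y\le Z\le Y^\lambda$ and $\|z\|\le1/5$, then there are
$\gg Y^{rd}Z^{-d}$ tuples $(s_1,\dots,s_r)\in\B^r$ with
\[\Big\|\sum_{i=1}^r\log(s_i/Y)-z\Big\|\le\frac1Z.\]
\end{lem}

\begin{proof}
Take $\kappa$ from Lemma \ref{Lem:Exp} applied with $2\lambda$, and choose $r\ge2$
with $r\kappa\ge d+1$. Let $w\ge0$ be a smooth function of integral $1$ supported
in the unit ball of $\A$. By Fourier inversion,
\begin{equation}\label{Eq:Fourier}
\frac{Z^d}{|\B|^r}\sum_{s_1,\dots,s_r\in\B}
w\Big(Z\Big(\sum_i\log\frac{s_i}Y-z\Big)\Big)
=\int\mu(u)^r\,\widehat w(u/Z)\,e(-u(z))\,du.
\end{equation}
The range $|u|>Z^2$ contributes $o(1)$ as $Y\to\infty$, by the rapid decay of
$\widehat w$. In the remaining range the integrand is $\ll(1+|u|)^{-d-1}$.

Let $\varphi$ be the probability density of the logarithm of a uniform point of
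$U$. For fixed $u$ we have $\widehat w(u/Z)\to1$ and
$\mu(u)\to\int\varphi(x)e(u(x))\,dx$. By dominated convergence,
\eqref{Eq:Fourier} tends to the $r$-fold convolution $\varphi^{*r}(z)$, uniformly
in $z$ and $Z$. Since $\varphi$ is bounded, and bounded below on $\|x\|\le1/5$, this
convolution is continuous and positive on $\|z\|\le1/5$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Smooth}]
Put $Y=H^{\delta/d}/4$ and $Z=H^d$, and take $r$ from Lemma \ref{Lem:Local} with
$\lambda=2d^2/\delta$. Let $\nu$ be the least integer with $(3Y)^\nu\ge Q^2H^d$, and
set $X=Y^r(3Y)^\nu$. Then
\begin{equation}\label{Eq:nu}
\nu\ll\frac{\log Q}{\log H},\qquad Q^2H^d\le X\le Q^{O(1)}.
\end{equation}

Call $\pi\in\cO$ \emph{prime} if each of its components generates a prime ideal.
We construct sequences of primes $\pi_1,\dots,\pi_\nu$ such that
\[\big\|\log(\pi_j/3Y)\big\|\le\frac15,\qquad
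\Big\|\sum_{i\le j}\log(\pi_i/3Y)\Big\|\le\frac1{10}\qquad(1\le j\le\nu).\]
If $v$ is the sum obtained so far, it suffices for the next logarithm to lie in
the ball of centre $-v$ and radius $1/10$. This ball contains one of a fixed
finite collection of open balls. So Lemma \ref{Lem:Hecke}, applied in each $K_i$,
gives $\gg(Y/\log Y)^d$ choices at every step.

Let $\|z\|\le1/10$. For each such sequence, with final sum $v$, we apply Lemma
\ref{Lem:Local} at the point $z-v$. We obtain
$\gg(X/Z)^d(c_2\log Y)^{-d\nu}$ tuples, for some constant $c_2$, whose product
satisfies
\begin{equation}\label{Eq:Product}
s=s_1\cdots s_r\,\pi_1\cdots\pi_\nu=X\exp(z'),\qquad\|z'-z\|\le1/Z.
\end{equation}
Each factor has a non-zero norm of size at most $(4Y)^d=H^\delta$. Hence $N(s)$ is
non-zero and has no prime factor above $H^\delta$.

We now bound the number of tuples with a given product $s$. In each $K_i$, the
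component of any $\pi_j$ has larger absolute norm than the components of
$s_1,\dots,s_r$, because $3e^{-1/5}>5/4$. Thus $s$ determines the ideals
$\pi_1\cO,\dots,\pi_\nu\cO$ up to $(\nu!)^d$ possibilities. It also determines the
ideal $s_1\cdots s_r\cO$, of norm at most $(2Y)^{rd}$. By the divisor bound, this
ideal has $\ll Y^{1/4}$ factorizations into $r$ ideals. Finally, all conjugates of
all factors have size $\asymp Y$, and only finitely many units have all their
conjugates below a given bound. So each ideal has $O(1)$ possible generators.

The number of distinct $s$ in \eqref{Eq:Product} is therefore
\[\gg(X/Z)^d\,Y^{-1/4}(c_3\nu\log Y)^{-d\nu}\]
for some constant $c_3$. By \eqref{Eq:nu} and \eqref{Eq:Range},
\[(c_3\nu\log Y)^{d\nu}
\le\exp\Big(O\Big(\frac{\log Q\log\log Q}{\log H}\Big)\Big)\le H^{\delta/4}\]
if $C$ is large enough. As $Y^{1/4}\le H^{\delta/4}$, there are
$\gg H^{-\delta/2}(X/Z)^d$ distinct products. Each satisfies
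$\|s/X-\exp(z)\|\le2/Z$.

It remains to vary $z$. Let
\[\mathcal K=\Big\{1+\sum_{0\le i<d}w_it^i\colon|w_i|\le c_0H^{-i}\Big\},\]
where $0<c_0<1/2$ is so small that $\|\log w\|\le1/10$ for $w\in\mathcal K$. This
box contains $\gg Z^dH^{-d(d-1)/2}$ points at mutual distance greater than $4/Z$.
We take $\exp(z)$ to be each of them in turn. Altogether we obtain
\[\gg H^{-\delta/2}X^dH^{-d(d-1)/2}\]
distinct elements $s$, and the coefficient of $t^i$ in each is at most $2XH^{-i}$
in size.

Fix a positive integer $b$ such that the elements of $b\cO$ have integer
coefficients, and put $B=3bX$. For each $s$, the polynomial $g=F+bs$ lies in
$\cG(B)$, and
\[\Res(F,g)=a^d\prod_{F(\theta)=0}g(\theta)=(ab)^dN(s).\]
Thus $\gg H^{-\delta/2}|\cG(B)|$ elements of $\cG(B)$ are $H^\delta$-smooth, which
proves the theorem.
\end{proof}

\section{The rank of the matrix of Frobenius conditions: Proof of Theorem
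\ref{Thm:Rank}}\label{Sec:Rank}

Let $S$ be the integral closure in $\Qb$ of $\Z[1/p\colon p\le y]$. Since $y$ is
large, $a$ is a unit of $S$, so the roots $\alpha_1,\dots,\alpha_d$ of $g$ lie in
$S$. If $g(t-m)$ is $y$-smooth, then $a^d\prod_iF(\alpha_i+m)$ is a unit of $S$,
and hence so is each factor. Now $\Delta$ divides $cF^j$ in $\Z[t]$ for some fixed
positive integers $c$ and $j$. Therefore
\begin{equation}\label{Eq:Unit}
\Delta(\alpha+m)\in S^\times\quad\text{for every root $\alpha$ of $g$.}
\end{equation}

Fix a root $\alpha$ and a finite set $\M$ of integers $m$ for which $g(t-m)$ is
$y$-smooth. Put $\Pi=\Gal(\Qb/\Q(\alpha))$ and $\Pi_0=\Gal(\Qb/k(\alpha))$. For
each $m\in\M$, Lemma \ref{Lem:Hom} allows us to choose a homomorphism
$\psi_m\colon R\to\Qb$ which is the identity on $\cO_k$ and sends $t$ to
$\alpha+m$. Its image is integral over $\Z[\alpha]$, and so lies in $S$.

For $\tau\in\Pi$, the maps $\tau\circ\psi_m$ and $\psi_m$ agree on $\Z[t]$. By
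Lemma \ref{Lem:Hom} and \eqref{Eq:Unit}, there is a unique $\rho_m(\tau)\in G$ with
\begin{equation}\label{Eq:rho}
\tau\circ\psi_m=\psi_m\circ\rho_m(\tau).
\end{equation}
Uniqueness shows that $\rho_m\colon\Pi\to G$ is a homomorphism. It is continuous,
as $\rho_m(\tau)$ is determined by $\tau(\psi_m(\xi))$. The same lemma with
$G'=G_0$ gives $\rho_m(\Pi_0)\subset G_0$. Let $\Gamma\subset G_0^{\M}$ be the
image of $\Pi_0$ under $(\rho_m)_{m\in\M}$. This is a finite $\ell$-group. The
following bound does not depend on the size of $\M$.

\begin{lem}\label{Lem:Gen}
The group $\Gamma$ is generated by $O(y)$ elements.
\end{lem}

\begin{proof}
Write $\Gamma=\Gal(E/k(\alpha))$. Suppose that $\tau\in\Pi_0$ lies in the inertia
group of a maximal ideal $\mathfrak P$ of $S$. By \eqref{Eq:rho},
$\psi_m(\rho_m(\tau)\xi-\xi)\in\mathfrak P$. If $\rho_m(\tau)\ne1$, this element
would divide the unit $\Delta(\alpha+m)$, which is impossible. Hence
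$E/k(\alpha)$ is unramified above every $p>y$.

Let $D$ be the least number of generators of $\Gamma$. By Burnside's basis
theorem, $\Gamma$ has a quotient $(\Z/\ell\Z)^D$. Put $K=k(\alpha,\zeta_\ell)$,
where $\zeta_\ell$ is a primitive $\ell$-th root of unity. Since $[K:k(\alpha)]$ is
prime to $\ell$, the field $K$ also has an extension with group $(\Z/\ell\Z)^D$
which is unramified above every $p>y$. Kummer theory then gives a subgroup of
$K^\times/K^{\times\ell}$ of order $\ell^D$, all of whose elements have valuation
divisible by $\ell$ at every prime above any $p>y$.

An element of this subgroup generates the $\ell$-th power of a fractional ideal
$\mathfrak a$ of $S\cap K$. Sending it to the ideal class of $\mathfrak a$ defines
a homomorphism. Its image has order at most the class number $h_K$, and its
kernel is represented by units of $S\cap K$. By Dirichlet's theorem, these units
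form a group with at most $[K:\Q](y+1)$ generators. Since $[K:\Q]\ll1$, we get
\[D\ll y+\log h_K.\]
Finally, $a\alpha$ is an algebraic integer whose conjugates are $O(B)$. So $K$ has
a $\Q$-basis of algebraic integers with conjugates of size $(2B)^{O(1)}$, and its
discriminant is at most $(2B)^{O(1)}$ in size. Minkowski's bound gives
$\log h_K\ll\log 2B\ll y$.
\end{proof}

We regard the indicator function $\mathbf 1_\cC$ as taking values in $\F_\ell$.

\begin{pro}\label{Pro:Dim}
The functions $\mathbf 1_\cC\circ\rho_m\colon\Pi\to\F_\ell$, for $m\in\M$, span a
space of dimension $\ll y^{|G_0|}$.
\end{pro}

\begin{proof}
Since $[\Pi:\Pi_0]\le[k:\Q]$, it suffices to treat their restrictions to one
coset $\tau_0\Pi_0$. These correspond to the functions
\[\gamma\longmapsto\mathbf 1_\cC\big(\rho_m(\tau_0)\gamma_m\big)\]
on $\Gamma$, where $\gamma_m$ is the $m$-th coordinate of $\gamma$. We extend them to
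linear forms on the group algebra $\F_\ell[\Gamma]$.

Let $I$ be the augmentation ideal of $\F_\ell[\Gamma]$, and put $n=|G_0|$. Because
$G_0$ is an $\ell$-group, the augmentation ideal of $\F_\ell[G_0]$ is nilpotent. It
has dimension $n-1$, so its $n$-th power is zero. Each of our forms factors through
a coordinate map $\F_\ell[\Gamma]\to\F_\ell[G_0]$, and therefore vanishes on $I^n$.

Let $\beta_1,\dots,\beta_D$ generate $\Gamma$. The elements $\beta_i-1$ lie in $I$
and generate $\F_\ell[\Gamma]$ as an algebra. Hence $\F_\ell[\Gamma]/I^n$ is spanned
by the products of fewer than $n$ of them, and has dimension at most $(D+1)^n$.
Lemma \ref{Lem:Gen} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Rank}]
Let $1\le m\le H$ be such that $g(t-m)$ is $y$-smooth and marked. Choose $\p_m$
above a prime $p>y$, and an isolated hit $n_m$ for $\p_m$, such that $n_m-m$ is a
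simple root of $g$ modulo $p$. Choose a homomorphism
$\phi_m\colon S\to\overline{\F}_p$ whose kernel contains $\p_m$, and a Frobenius
automorphism $\tau_m\in\Gal(\Qb/\Q)$ for it, so that
\begin{equation}\label{Eq:Frob}
\phi_m(\tau_mz)=\phi_m(z)^p\qquad(z\in S).
\end{equation}
Since the root is simple, exactly one root $\alpha$ of $g$ satisfies
$\phi_m(\alpha)=n_m-m$. By \eqref{Eq:Frob}, $\tau_m\alpha$ has the same property,
so $\tau_m\alpha=\alpha$. We assign $m$ to this root.

Fix a root $\alpha$, and let $\M$ be the set of integers assigned to it. As $g$ has
at most $d$ roots, it suffices to show that $|\M|\ll Jy^{|G_0|}$. For $m\in\M$ we
have $\tau_m\in\Pi$, so we may form the matrix
\[A(m,m')=\mathbf 1_\cC\big(\rho_{m'}(\tau_m)\big)\qquad(m,m'\in\M).\]
By Proposition \ref{Pro:Dim}, its rank over $\F_\ell$ is $\ll y^{|G_0|}$.

To identify its entries, put $\Psi=\phi_m\circ\psi_{m'}$ and $n=n_m-m+m'$. The
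kernel of $\Psi$ is a maximal ideal of $R$ containing $\p_m$ and $t-n$, and
$p\nmid\Delta(n)$ by \eqref{Eq:Unit}. By \eqref{Eq:rho} and \eqref{Eq:Frob},
\[\Psi\big(\rho_{m'}(\tau_m)z\big)=\phi_m\big(\tau_m\psi_{m'}(z)\big)=\Psi(z)^p
\qquad(z\in R).\]
Thus $\rho_{m'}(\tau_m)\in\Fr_{\p_m}(n)$. In other words,
\[A(m,m')=1\quad\Longleftrightarrow\quad n_m-m+m'\text{ is a hit for }\p_m.\]
In particular $A(m,m)=1$. Since $n_m$ is isolated and $\M\subset[1,H]$, there are
fewer than $J$ indices $m'<m$ with $A(m,m')=1$.

Now select the largest $m\in\M$, remove it together with these indices $m'$, and
repeat with what is left. Each step removes at most $J$ indices, so at least
$|\M|/J$ are selected. On the selected indices $A$ is triangular with ones on the
diagonal. Therefore $|\M|/J\le\operatorname{rank}A\ll y^{|G_0|}$.
\end{proof}

\section{Character values and factorization types: Proofs of Corollaries
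\ref{Cor:Char} and \ref{Cor:Poly}}\label{Sec:Cor}

\begin{proof}[Proof of Corollary \ref{Cor:Char}]
Take $L=\Q(\zeta_q,t,f_1^{1/q},\dots,f_r^{1/q})$, and choose $\Delta$ divisible by
$f_1\cdots f_r$. The group $\Qb(t)^\times/\Qb^\times$ is free abelian, so the $f_i$
are also independent modulo $q$-th powers. By Kummer theory $k=\Q(\zeta_q)$, and
$G_0$ consists of all the maps $f_i^{1/q}\mapsto\omega_if_i^{1/q}$.

If $\chi\pmod p$ has order $q$, then $p$ splits completely in $k$. Each element of
$G_0$ is then an admissible class. Moreover, there is $\p\mid p$ such that
$\chi(x)\equiv x^{(p-1)/q}\pmod\p$ for all integers $x$. For $p\nmid\Delta(n)$, the
element $\Fr_\p(n)$ multiplies $f_i^{1/q}$ by the $q$-th root of unity congruent to
$f_i(n)^{(p-1)/q}$, which is $\chi(f_i(n))$. The result follows from Theorem
\ref{Thm:Main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Poly}]
Let $L$ be the splitting field of $P$, and choose $\Delta$ divisible by the
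discriminant of $P$. Suppose that $P(n_0,X)$ is squarefree modulo $p$. By Lemma
\ref{Lem:Hom}, there are $\psi\colon R\to\overline{\F}_p$ with $\psi(t)=n_0$ and
$\sigma\in G$ with $\psi(\sigma z)=\psi(z)^p$ for all $z\in R$. The cycle type of
$\sigma$ on the roots of $P$ is the factorization type of $P(n_0,X)$ modulo $p$.
The class $\cC$ of $\sigma$ is admissible at $\p=\cO_k\cap\ker\psi$, and every $n$
with $\Fr_\p(n)=\cC$ gives the same type. Theorem \ref{Thm:Main} proves the first
assertion.

If $P$ is the $j$-th iterate of $X^2+t$, then $G$ embeds in the automorphism group
of the binary rooted tree of depth $j$, which is a $2$-group. Odoni \cite{Od} proved
that $G_0$ is this whole group. Hence $k=\Q$ and all classes are admissible. The
group contains a $2^j$-cycle, and we apply Theorem \ref{Thm:Main} to its class.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} N. Bourbaki, \emph{Commutative algebra, Chapters 1--7}, Springer,
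1989.

\bibitem{BLP} J. P. Buhler, H. W. Lenstra, Jr. and C. Pomerance, \emph{Factoring
integers with the number field sieve}, in Lecture Notes in Math. 1554, Springer,
1993.

\bibitem{BPZ} H. M. Bui, K. Pratt and A. Zaharescu, \emph{A problem of
Erd\H os--Graham--Granville--Selfridge on integral points on hyperelliptic
curves}, Math. Proc. Cambridge Philos. Soc. 176 (2024).

\bibitem{Bu62} D. A. Burgess, \emph{On character sums and primitive roots}, Proc.
London Math. Soc. (3) 12 (1962).

\bibitem{Bu63} D. A. Burgess, \emph{A note on the distribution of residues and
non-residues}, J. London Math. Soc. 38 (1963).

\bibitem{Co} A. Cochrane, \emph{Breaking the square-root barrier for Paley cliques
and bilinear character sums}, arXiv:2612.36673.

\bibitem{DW} Z. Dong and R. Wang, \emph{Explicit bounds for odd order character
sums}, arXiv:2612.28150.

\bibitem{En} A. Entin, \emph{Factorization statistics of restricted polynomial
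specializations over large finite fields}, Israel J. Math. 242 (2021).

\bibitem{FJ} M. D. Fried and M. Jarden, \emph{Field arithmetic}, 3rd ed., Springer,
2008.

\bibitem{GS} E. S. Golod and I. R. Shafarevich, \emph{On the class field tower},
Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964).

\bibitem{Gr} V. Grolmusz, \emph{Superpolynomial size set-systems with restricted
intersections mod 6 and explicit Ramsey graphs}, Combinatorica 20 (2000).

\bibitem{He} E. Hecke, \emph{Eine neue Art von Zetafunktionen und ihre Beziehungen
zur Verteilung der Primzahlen II}, Math. Z. 6 (1920).

\bibitem{KS} S. V. Konyagin and I. E. Shparlinski, \emph{Quadratic non-residues in
short intervals}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem{KR} P. Kurlberg and L. Rosenzweig, \emph{The Chebotarev density theorem
for function fields---incomplete intervals}, Finite Fields Appl. 73 (2021).

\bibitem{LN} Y. Lamzouri and K. Nath, \emph{The distribution of the maximum of
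cubic character sums}, arXiv preprint, 2024.

\bibitem{Li} Yu. V. Linnik, \emph{A remark on the least quadratic non-residue},
C. R. (Doklady) Acad. Sci. URSS 36 (1942).

\bibitem{Mi} T. Mitsui, \emph{Generalized prime number theorem}, Japan. J. Math. 26
(1956).

\bibitem{Mo} H. L. Montgomery, \emph{The analytic principle of the large sieve},
Bull. Amer. Math. Soc. 84 (1978).

\bibitem{MSSX} M. Munsch, I. E. Shparlinski, Y.-C. Sun and Y. Xiao, \emph{A large
sieve inequality for sums of Legendre symbols over short intervals},
arXiv:2604.23661.

\bibitem{Od} R. W. K. Odoni, \emph{Realising wreath products of cyclic groups as
Galois groups}, Mathematika 35 (1988).

\bibitem{Ti} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd
ed., Oxford University Press, 1986.

\end{thebibliography}
\end{document}
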